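# Bernoulli splitting for affine maps of homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any connected Lie group and $G/H$ a homogeneous space of finite volume. We prove that every affine map of $G/H$ is isomorphic to the product of a Bernoulli shift and an explicit affine quotient of zero entropy. In particular, affine maps with the $K$ property are Bernoulli, which is Dani's conjecture for arbitrary Lie groups. No rate of mixing is used. We also show that the splitting fails for a lattice in a locally compact group.

## 1. Introduction

Bernoulli shifts have the $K$ property: all their nontrivial factors have positive entropy. Ornstein showed that the converse is false [O1]. He also disproved Pinsker's conjecture that every ergodic system is the product of a $K$-system and a system of zero entropy [O2]. Algebraic systems have proved better behaved. Ergodic automorphisms of tori [Kz] and of nilmanifolds [GS] are Bernoulli, as are geodesic flows of hyperbolic surfaces [OW].

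Dani studied the $K$ property for homogeneous systems [D1]. He proved that it implies the Bernoulli property when the adjoint action is diagonalizable on the center space [D2]. The implication without this hypothesis is known as Dani's conjecture (see [K] and [Mo, §3]). Kanigowski [K] proved it for translations on quotients of semisimple groups by irreducible lattices, and derived a splitting for other semisimple quotients. Dolgopyat, Kanigowski and Rodriguez Hertz [DKR] then showed that exponentially mixing volume preserving $C^{1+\alpha}$ diffeomorphisms of compact manifolds are Bernoulli. Both proofs rest on exponential equidistribution of unstable leaves; see [Dou], [DQ] for recent extensions to skew products. Rudolph's theorem [Ru] needs no rate, but it is limited to isometric extensions.

Here we treat all Lie groups. Let $G$ be a connected Lie group and $H$ a closed subgroup such that $X=G/H$ carries an invariant probability measure $\mu$. An *affine map* of $X$ is a map
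$$T(xH)=g\alpha(x)H,\qquad g\in G,\quad \alpha\in\operatorname{Aut}(G),\quad \alpha(H)=H.$$
Let $N$ be the normal subgroup generated by the stable and unstable horospherical subgroups of $T$. Let $\pi:X\to Z=G/\overline{NH}$ be the projection, and $T_Z$ the affine map induced on $Z$.

**Theorem 1.1.** *For every affine map $T$, the map $T_Z$ has zero entropy, and $T$ is isomorphic to $T_Z\times B$ for a Bernoulli shift $B$ of finite entropy. The first coordinate of the isomorphism is $\pi$.*

The space $X$ need not be compact, $H$ need not be discrete, and $T$ need not be ergodic. The entropy of $B$ is the number $\chi$ of Section 3.1. We regard the one-point system as a Bernoulli shift. Three consequences follow.

**Corollary 1.2 (Dani's conjecture).** *For an affine map, the following are equivalent: $T$ is Bernoulli; $T$ has the $K$ property; $NH$ is dense in $G$.*

**Corollary 1.3.** *Two affine maps are isomorphic if and only if they have the same entropy and their quotients $T_Z$ are isomorphic.*

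Indeed, $Z$ is the Pinsker factor of $T_Z\times B$, and Bernoulli shifts of equal entropy are isomorphic [O3].

**Corollary 1.4.** *An ergodic homogeneous flow on $G/H$ is the product of the induced flow on $Z$ and a Bernoulli flow.*

Indeed, $N$ is the same for all nonzero times, and some time-$t$ map is ergodic. By Fieldsteel's theorem [F], a factor of a finite entropy flow has a Bernoulli complement as soon as it has one for an ergodic time-$t$ map.

**Example 1.5.** Let $W=\mathfrak{sl}_2(\mathbb R)$ and $G=(SL_2(\mathbb R)\ltimes W^2)\times\mathbb R$. Take a free subgroup $\Gamma_0$ of finite index in $SL_2(\mathbb Z)$ and a homomorphism $\varphi:\Gamma_0\to\mathbb R$ with an irrational value. Put
$$H=\{(\gamma,w,\varphi(\gamma)+k):\gamma\in\Gamma_0,\ w\in\mathfrak{sl}_2(\mathbb Z)^2,\ k\in\mathbb Z\}.$$
Let $g=\operatorname{diag}(2,1/2)$, and let $\alpha$ act by $(w_1,w_2)\mapsto(w_1+w_2,w_2)$ on $W^2$ and trivially on the other factors. The center space has a Jordan block, $G$ is not semisimple, and $X$ is not compact. Since $NH$ is dense, $T$ is Bernoulli. This includes Liouville values of $\varphi$, the standard source of slow mixing in circle extensions [Do].

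One may ask whether Theorem 1.1 holds for all locally compact groups. It does not. Let $G_1$ be the group of type-preserving automorphisms of the $5$-regular tree.

**Theorem 1.6.** *There are a lattice $\Gamma$ in $G=G_1\times(SL_2(\mathbb R)\ltimes\mathbb R^2)$ and an ergodic translation of $G/\Gamma$ which is not isomorphic to the product of a Bernoulli shift and a system of zero entropy.*

We do not know whether the $K$ property implies the Bernoulli property in that wider setting.

As in [OW] and [K], we verify a very weak Bernoulli condition. As in [K], the growth on the center space forces us to work at polynomially small scales. The difference is that we do not estimate correlations. We perturb $T$ by a noise too small to affect orbit names, and we look for a step at which the noise produces almost no entropy. Such increments are familiar from random walks [KV], [BDKY]. At that step a quantitative Mautner argument gives almost invariance under $N$. We pass from $N$ to its orbit closures using a Diophantine estimate of Katznelson's type [Kz] and the Solovay–Kitaev iteration [DN], which was applied to compact group extensions in [Do]. The remaining directions turn out to be isometric.

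**Outline of the paper.** Section 2 fixes notation. Section 3 describes the fibres of $\pi$, computes the entropy and states an equidistribution lemma, whose proof is in the appendix. Section 4 proves Theorem 1.1, and Section 5 proves Theorem 1.6.

## 2. Basic definitions

We write $\|\cdot\|$ for the total variation norm and $T\sigma$ for the push-forward of a measure $\sigma$.

### 2.1. The relative very weak Bernoulli property

Fix a finite partition $\mathcal P$. For probability measures $\sigma,\sigma'$ on $X$ put
$$\bar d_n(\sigma,\sigma')=\inf_\lambda\frac1n\sum_{i=0}^{n-1}\lambda\{(x,x'):\mathcal P(T^ix)\ne\mathcal P(T^ix')\},$$
where $\lambda$ runs over the couplings of $\sigma$ and $\sigma'$. This is a jointly convex pseudometric, and
$$\bar d_n(\sigma,\sigma')\le\|\sigma-\sigma'\|,\qquad |\bar d_n(T\sigma,T\sigma')-\bar d_n(\sigma,\sigma')|\le1/n.\tag{2.1}$$
Given a factor $(Z,\nu)$ with conditional measures $\mu_z$, define
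$$\Phi_n(z)=\sup_{m}\sum_{E\in\bigvee_{i=1}^mT^i\mathcal P}\mu_z(E)\,\bar d_n\big(\mu_z(\cdot\,|E),\mu_z\big).$$
By convexity the sum increases with $m$. The partition is *very weak Bernoulli (VWB) over $Z$* if $\inf_n\int\Phi_n\,d\nu=0$.

**Theorem 2.1** (Thouvenot [T]; see also [Ra], [Ki]). *Let $T$ be ergodic of finite entropy. Suppose that an increasing sequence of finite partitions, each VWB over $Z$, generates the $\sigma$-algebra. Then $T$ is isomorphic over $Z$ to the product of $T_Z$ and a Bernoulli shift.*

### 2.2. Affine maps

Let $d=\dim G$, $\tau(x)=g\alpha(x)g^{-1}$ and $A=d\tau$, so that $T(e^vx)=e^{Av}Tx$. Let $\Delta$ act as $\log|\lambda|$ on the generalized $\lambda$-eigenspace of $A$. It is a real diagonalizable derivation of $\mathfrak g$, and $e^\Delta$ is the hyperbolic Jordan component of $A$. We have
$$A=A_0e^\Delta=e^\Delta A_0,\qquad \|A_0^i\|=O(|i|^{d-1})\quad(i\neq0).$$
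The signs of the eigenvalues of $\Delta$ give a splitting $\mathfrak g=\mathfrak g^+\oplus\mathfrak g^0\oplus\mathfrak g^-$. Fix an inner product for which $\Delta$ is symmetric. Give $G$ the corresponding right-invariant metric and $X$ the quotient metric.

The subalgebra $\mathfrak n$ generated by $\mathfrak g^\pm$ is normalized by $\mathfrak g^0$. So it is an ideal, invariant under $A$ and $d\alpha$. Its connected subgroup is $N$. Put $L=\overline{NH}$, so that $Z=G/L$, and let $\nu=\pi\mu$. The space $L/H$ has an invariant probability measure [R, Lemma 1.6], whose translates are the conditional measures $\mu_z$. Each $\mu_z$ is $N$-invariant. The operator
$$\Pi\sigma=\int\mu_{\pi x}\,d\sigma(x)$$
commutes with $G$ and with $T$.

### 2.3. Partitions and noise

A partition is *regular* if it is generated by finitely many relatively compact smooth balls. Let $\partial_s\mathcal P$ be the closed $s$-neighbourhood of the boundaries of the atoms. For regular $\mathcal P$ we have
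$$\mu(\partial_s\mathcal P)=O(s).\tag{2.2}$$

Let $\xi=\xi^++\xi^0+\xi^-$ be a random vector in $\mathfrak g$ with a smooth density supported in the unit ball. Let $\kappa_r$ be the law of $e^{r\xi^0}e^{r\xi^-}e^{r\xi^+}$. For small $r$ it has a smooth density, supported in the $3r$-ball, with first derivatives $O(r^{-d-1})$. Hence, for every probability measure $\sigma$ on $X$ and every $v\in\mathfrak g$,
$$\|e^v(\kappa_r*\sigma)-\kappa_r*\sigma\|=O(|v|/r).\tag{2.3}$$
Moreover, on each compact set the density of $\kappa_r*\sigma$ and its gradient are $O(r^{-d-1})$, uniformly in $\sigma$.

### 2.4. Outline of the proof of Theorem 1.1

To compare names of length $n$, we insert a noise of size $n^{-d}$ about $\sqrt n$ times, at intervals of order $\log^2n$. This takes time $o(n)$ and hardly changes the names. After the first insertion only $O(\log n)$ entropy remains to be produced, so some insertion produces almost none. The measure at that moment is almost invariant under stable and unstable translations, with a polynomially small error. Lemma 3.5 shows that such a measure is almost uniform on the fibres of $\pi$, after a small isometric averaging.

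## 3. Preliminary results on homogeneous spaces

### 3.1. Structure of the fibres

Let $\mathcal A\subset GL(\mathfrak g)$ be the group generated by $\operatorname{Ad}(H)$ and $d\alpha$.

**Lemma 3.1.** (a) *$\operatorname{Ad}(L)$ lies in the Zariski closure of $\operatorname{Ad}(H)$.*

(b) *$\Delta$ lies in the linear span of $\mathcal A$, and it preserves $\operatorname{Ad}(x)\mathfrak h$ for every $x\in G$.*

*Proof.* We use Borel density in the form of [D3]. If a linear map preserves a probability measure on a projective space, then its hyperbolic and unipotent components fix the support pointwise. By Chevalley's theorem the same holds on $GL(\mathfrak g)/\mathcal B$ for an algebraic subgroup $\mathcal B$. Push $\mu$ forward by $xH\mapsto\operatorname{Ad}(x)\mathcal B$.

For (a), let $\mathcal B$ be the closure of $\operatorname{Ad}(H)$. The maps $\operatorname{Ad}(e^v)$, $v\in\mathfrak g^\pm$, are unipotent and preserve the image measure. So they lie in $\mathcal B$.

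For (b), let $\mathcal B$ be the closure of $\mathcal A$. The image measure is $A$-invariant, so $e^\Delta\in\operatorname{Ad}(x)\mathcal B\operatorname{Ad}(x)^{-1}$ for all $x$. Finally, $\Delta$ is a polynomial in $e^\Delta$. ∎

Let $\chi$ be the sum of the positive eigenvalues of $\Delta$ on $\mathfrak g/\operatorname{Ad}(x)\mathfrak h$. The multiplicities are continuous in $x$, hence constant.

By (a), $L$ normalizes $H^0$. Since $NH$ is dense in $L$, we have $L=L^0H$. Let $P$ be the universal cover of $L^0/H^0$, and $\Gamma\subset P$ the preimage of $(H\cap L^0)/H^0$. Then $\Gamma$ is a lattice and $L/H=P/\Gamma$. The group $\mathcal A$ acts on $P$ preserving $\Gamma$, and $\Delta$ acts on $\mathfrak p=\mathfrak l/\mathfrak h$.

Bars denote images in $\mathfrak p$ and the corresponding connected subgroups of $P$. The group $\bar N\Gamma$ is dense in $P$. The proof of (a) therefore shows that $\operatorname{Ad}(\Gamma)$ is Zariski dense in $\operatorname{Ad}(P)$. In particular, $\Gamma$-invariant subspaces of $\mathfrak p$ are ideals.

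The group $P$ acts on the right on the covering $\hat X=G/H^0$ of $X$, commuting with $G$. The left $N$-orbits in $\hat X$ are the right $\bar N$-orbits. The group $P$ multiplies the lift $\hat\mu$ of $\mu$ by a positive character which is trivial on the lattice $\Gamma$. Hence it preserves $\hat\mu$.

**Lemma 3.2.** *The radical $\mathfrak m$ of $\mathfrak n$ is nilpotent, and $\Delta\mathfrak m$ generates it as an ideal of $\mathfrak n$.*

*Proof.* Let $\mathfrak m'$ be the ideal of $\mathfrak n$ generated by $\Delta\mathfrak m$. Then $\Delta$ vanishes on the radical of $\mathfrak n/\mathfrak m'$. So eigenvectors with nonzero eigenvalue centralize this radical. They generate $\mathfrak n/\mathfrak m'$, which is therefore reductive. They also lie in its derived algebra, so it is semisimple and $\mathfrak m'=\mathfrak m$. A derivation of a solvable algebra takes values in its nilradical, so $\mathfrak m$ is nilpotent. ∎

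Write $P=R\rtimes S$, with $R$ the radical and $S$ a Levi subgroup. Note that $\mathfrak m$ is an $\mathcal A$-invariant ideal of $\mathfrak g$, and that $\bar{\mathfrak m}=\bar{\mathfrak n}\cap\mathfrak r$.

**Proposition 3.3.**

1. *$R$ is nilpotent and $\Lambda=\Gamma\cap R$ is a lattice in $R$. Thus $\mathfrak r$ has the $\mathcal A$-invariant rational form $\mathfrak r_{\mathbb Q}=\operatorname{span}_{\mathbb Q}\log\Lambda$.*
2. *$\bar{\mathfrak m}$ is defined over a number field.*
3. *The smallest rational subspace $\mathfrak r_1\supset\bar{\mathfrak m}$ contains $[\mathfrak p,\mathfrak r]$.*
4. *There is an $\mathcal A$-invariant subspace $\mathfrak c$ of the center of $\mathfrak p$, on which $\mathcal A$ acts through a finite group, such that $P=SR_1C$. Here $R_1=\exp\mathfrak r_1$ and $C=\exp\mathfrak c$.*

*Proof.* (1) By Auslander's theorem [R, 8.24], the closure of the image $\Gamma_S$ of $\Gamma$ in $P/R$ has solvable identity component. This component is normal by Zariski density, hence trivial. So $\Gamma_S$ and $\Lambda$ are lattices in $P/R$ and $R$ [R, 1.13]. By Mostow's theorem [R, 3.3], $\Lambda$ meets the nilradical of $R$ in a lattice. Thus $\Gamma$ acts by integer matrices on its Lie algebra $\mathfrak r_0$.

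The Zariski closure of this action is a connected $\mathbb Q$-group containing the image of $P$. In its maximal torus quotient, $\Gamma$ has discrete image [PR, §4.1]. The image of $\bar N$ is trivial, since $\bar N$ is generated by Ad-unipotent elements. By density of $\bar N\Gamma$, the image of $P$ is trivial, and so is the torus. Hence $R$ acts unipotently on $\mathfrak r_0\supset[\mathfrak r,\mathfrak r]$, and $R$ is nilpotent.

(2) We have $\Delta\mathfrak r\subset\bar{\mathfrak n}\cap\mathfrak r=\bar{\mathfrak m}$, and $\mathcal A$-submodules of $\mathfrak r$ are ideals of $\mathfrak p$. By Lemma 3.2, $\bar{\mathfrak m}$ is the smallest submodule containing $\Delta\mathfrak r$.

Let $\mathcal S$ be a set of isomorphism classes of composition factors of the $\mathcal A$-module $\mathfrak r_{\mathbb C}$. Let $W_{\mathcal S}$ be the smallest submodule whose quotient has all its composition factors in $\mathcal S$. Since $\Delta$ is diagonalizable and lies in the span of $\mathcal A$, we get $\bar{\mathfrak m}_{\mathbb C}=W_{\mathcal S}$ for the set $\mathcal S$ of classes killed by $\Delta$. As $\mathcal A$ acts rationally, $\operatorname{Aut}(\mathbb C)$ permutes the finitely many spaces $W_{\mathcal S}$. So each of them is defined over a number field.

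(3) The space $\mathfrak r_1$ is $\mathcal A$-invariant, hence an ideal. On $\mathfrak r/\mathfrak r_1$ the group $\bar N$ acts trivially, because $[\bar{\mathfrak n},\mathfrak r]\subset\bar{\mathfrak m}$, and $\Gamma$ acts by integer matrices. By density, $P$ acts trivially.

(4) The Zariski closure of $\operatorname{Ad}(P)|_{\mathfrak r}$ is a $\mathbb Q$-group $\mathbf U\rtimes\mathbf S$, where $\mathbf U$ comes from $R$ and $\mathbf S$ from $S$. Levi subgroups over $\mathbb Q$ exist, and any two are conjugate under $\mathbf U(\mathbb Q)$ [PR, Theorem 2.3]. After conjugating $S$ by an element of $R$, we may assume that $\mathbf S$ is defined over $\mathbb Q$. This does not change $SR_1$, which is normal by (3).

The center $\mathfrak z$ of $\mathfrak r$ is the direct sum of the rational subspaces $\mathfrak z_0$, the center of $\mathfrak p$, and $\mathfrak z_1=[\mathfrak s,\mathfrak z]$. Put $S'=S\exp\mathfrak z_1$ and $R_{\mathbb Q}=\exp\mathfrak r_{\mathbb Q}$, and consider the subgroup
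$$P_{\mathbb Q}=R_{\mathbb Q}\cdot\{s\in S':\ s\text{ acts rationally on }\mathfrak r\}.$$
The preimage of $\operatorname{Lie}\mathbf S$ in $\mathfrak p$ is $\mathfrak s+\mathfrak z$, whose derived algebra is $\operatorname{Lie}S'$. So $\mathbf S$ determines $S'$. Therefore each $\beta\in\mathcal A$ maps $S'$ to an $R_{\mathbb Q}$-conjugate of itself, and $P_{\mathbb Q}$ is $\mathcal A$-invariant.

If $\gamma=ps\in\Gamma$ with $p\in R$ and $s\in S$, then both factors act rationally on $\mathfrak r$. So $p\in R_{\mathbb Q}\exp\mathfrak z$, and $\Gamma\subset(\exp\mathfrak z_0)P_{\mathbb Q}$. Since $P_{\mathbb Q}\cap\exp\mathfrak z_0=\exp\mathfrak z_{0,\mathbb Q}$, reduction modulo $P_{\mathbb Q}$ gives an $\mathcal A$-equivariant homomorphism
$$\phi:\Gamma\to\mathfrak z_0/\mathfrak z_{0,\mathbb Q}=\mathfrak z_{0,\mathbb Q}\otimes_{\mathbb Q}(\mathbb R/\mathbb Q).$$
It vanishes on $\Lambda$.

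The normalizer of $\Gamma_S$ in $\operatorname{Aut}(P/R)$ is discrete, because its identity component centralizes a Zariski dense subgroup. It contains $\operatorname{Ad}(\Gamma_S)$, which has finite covolume and hence finite index in it. So a normal subgroup $\mathcal A_0$ of finite index in $\mathcal A$ acts on $\Gamma_S$ by inner automorphisms. It therefore fixes every value of $\phi$. Let $\mathfrak c$ be the rational space of $\mathcal A_0$-fixed vectors in $\mathfrak z_0$. Then $\phi$ takes values in $\mathfrak c/\mathfrak c_{\mathbb Q}$, that is, $\Gamma\subset CP_{\mathbb Q}$.

By (3), $P/SR_1C$ is the vector group $\mathfrak r/(\mathfrak r_1+\mathfrak c)$, and $S'$ maps trivially to it. So the image of $\Gamma$ consists of rational vectors. Lattices in connected Lie groups are finitely generated (see [GSl]), so this image is discrete. It is also dense, since $\bar{\mathfrak n}/\bar{\mathfrak m}$ is semisimple and $\bar N$ maps trivially. Hence the vector group is trivial. ∎

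### 3.2. Entropy

The next lemma is a form of the Ruelle and Pesin formulas. We include the standard argument because $X$ may be noncompact and $H$ nondiscrete.

**Lemma 3.4.** *Every $T$-invariant probability measure $\mu'$ has entropy at most $\chi$. Equality holds if $\mu'$ is ergodic and $N$-invariant.*

*Proof.* Fix a compact set $K$ and $s>0$. Let $D_n(s)$ be the set of $w\in G$ with $\operatorname{dist}(\tau^iw,e)\le s$ for $0\le i\le n$. The space $\mathfrak q_x=(\operatorname{Ad}(x)\mathfrak h)^\perp$ is $\Delta$-invariant, and $v\mapsto e^vx$ is a chart on a small ball of $\mathfrak q_x$, uniformly for $x\in K$. For large $n$, the set $D_n(s/2)$ contains $e^v$ whenever $\max_{0\le i\le n}|e^{i\Delta}v|\le n^{-d}$. Hence $\mu(D_n(s/2)x)\ge e^{-\chi n-o(n)}$ on $K$.

A maximal disjoint family of these sets gives a cover of $K$ by at most $e^{\chi n+o(n)}$ sets $D_n(s)x_j$. The index $j$ predicts each of the first $n$ symbols of a $\mathcal P$-name with error probability at most $\mu'(K^c)+\mu'(\partial_s\mathcal P)$. If $\mathcal P$ has $\mu'$-null boundary, this can be made arbitrarily small. Fano's inequality gives the upper bound.

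For the lower bound, let $U=\exp\mathfrak g^+$, and let $U_s$ be its ball of radius $s\le1$. The $U$-orbits have constant dimension, so they form a foliation. Their tangent spaces are $\mathfrak g^+/(\mathfrak g^+\cap\operatorname{Ad}(x)\mathfrak h)$. Since $A^n=A_0^ne^{n\Delta}$, the leafwise Jacobian of $T^n$ is $e^{\chi n+O(\log n)}$ everywhere. Also, $T(U_sx)$ is covered by $c_0$ sets $U_sy$, where $c_0$ does not depend on $x$ or $s$.

Take a compact set $K$ with $\mu'(K)>1-\epsilon$. Foliation charts provide $s$, and a finite partition of $K$ into small sets $Q$, such that each $T(U_sx)\cap Q$ lies in a single set $U_sy$ with $y\in K$. Add $K^c$ as one more atom.

Consider a cylinder $E$ for the times $0,\dots,n$, with at most $2\epsilon n$ symbols $K^c$ and none at either end. By induction, $T^n(U_sx\cap E)$ is covered by $c_0^{2\epsilon n}$ sets $U_sy$ with $y\in K$. So $U_sx\cap E$ has leaf volume at most $c_0^{2\epsilon n}e^{-\chi n+o(n)}$. Averaging $\mu'(E)=\mu'(u^{-1}E)$ over $u\in U_s$ gives the same bound for $\mu'(E)$. These cylinders have total measure at least $1-2\epsilon-o(1)$. By the Shannon–McMillan theorem, the entropy is at least $\chi-2\epsilon\log c_0$. ∎

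### 3.3. An equidistribution lemma

Fix an $\mathcal A$-invariant Euclidean norm on $\mathfrak c$. Let $C_\theta$ be the exponential of the closed ball of radius $\theta$. For $x\in X$, let $\mathcal C_\theta\delta_x$ be the law of the image of $\hat xc$ in $X$, where $\hat x\in\hat X$ lifts $x$ and $c$ is uniform in $C_\theta$.

By $\mathcal A$-invariance, this does not depend on the lift, and the Markov operator $\mathcal C_\theta$ commutes with $T$. It also commutes with $G$, preserves $\mu$, and satisfies $\Pi\mathcal C_\theta=\Pi$.

Call $e^v$ an *$n$-move* if $v\in\mathfrak g^+\cup\mathfrak g^-$ and $|v|\le\exp(\log^{3/2}n)$. A probability measure $\psi$ on $X$ is *$n$-flat* if
$$\|e^v\psi-\psi\|\le n^{-1/5}$$
for all $n$-moves $e^v$, and for all $v\in\mathfrak g^0$ with $|v|\le n^{-d-1}$.

**Lemma 3.5.** *Fix $\theta>0$ and a compact set $K\subset X$. As $n\to\infty$, uniformly over $n$-flat measures $\psi$,*
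$$\|\mathcal C_\theta\psi-\Pi\psi\|\le2\,\mathcal C_\theta\psi(K^c)+2\,\Pi\psi(K^c)+o(1).$$

The proof is in the appendix.

## 4. Proof of the relative VWB property

### 4.1. Proof of Theorem 1.1

**Proposition 4.1.** *For every regular partition, $\int\Phi_n\,d\nu\to0$ as $n\to\infty$.*

We first deduce the theorem from this statement.

*Proof of Theorem 1.1.* Apply Lemma 3.4 to $T_Z$. Since $\mathfrak g^+\subset\mathfrak l$, every invariant measure on $Z$ has zero entropy.

Let $f\in L^2(\mu)$ be $T$-invariant. For $v\in\mathfrak g^\pm$, the norm $\|f\circ e^{A^iv}-f\|_2$ does not depend on $i$, and it tends to zero in one direction of time. So $f$ is $N$-invariant. Its lift to $\hat X$ is right invariant under $\bar N\Gamma$, hence under $P$. Thus $f$ is a function on $Z$. It follows that, if $\nu_\omega$ are the ergodic components of $\nu$, those of $\mu$ are $\mu_\omega=\int\mu_z\,d\nu_\omega(z)$. They have entropy $\chi$ by Lemma 3.4.

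Take an increasing generating sequence of regular partitions. By Proposition 4.1 and Fatou's lemma, each of them is VWB over $Z$ for almost every $\mu_\omega$. Fix a Bernoulli shift $(\Sigma,\beta,B)$ of entropy $\chi$. By Theorem 2.1 and Ornstein's theorem, almost every $(X,\mu_\omega)$ is isomorphic over $Z$ to $(Z\times\Sigma,\nu_\omega\times\beta)$. This proves the theorem for ergodic $T$.

In general, encode such an isomorphism by its graph. This is a $T\times B$-invariant measure $\lambda$ on $X\times\Sigma$ which projects to $\mu_\omega$ and to $\nu_\omega\times\beta$, both projections being injective mod $0$. These conditions are Borel in $(\omega,\lambda)$; injectivity is the vanishing of countably many conditional entropies. The Jankov–von Neumann theorem gives a measurable choice $\lambda_\omega$. Since $\omega$ is a function of $z$, the average of the $\lambda_\omega$ is the graph of the required isomorphism. ∎

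### 4.2. Proof of Proposition 4.1

For large $n$ set
$$r=n^{-d},\qquad\ell=\lceil\log^2n\rceil,\qquad J=\lfloor\sqrt n\rfloor,\qquad\mathcal K\sigma=\kappa_r*T^{2\ell}\sigma.$$

**Proposition 4.2 (Main Proposition).** *For every $\theta>0$,*
$$\lim_{n\to\infty}\int_X\|(\mathcal C_\theta-\Pi)\mathcal K^J\delta_x\|\,d\mu(x)=0.$$

We postpone its proof to Section 4.3.

*Proof of Proposition 4.1.* Fix $m$; no estimate below depends on it. Choose $x$ with law $\mu$. Let $z=\pi x$, let $E$ be the atom of $\bigvee_1^mT^i\mathcal P$ containing $x$, and put $\sigma=\mu_z(\cdot\,|E)$. Then $\mathbb E\sigma=\mu$ and $\Pi\sigma=\mu_z$. We must bound $\mathbb E\,\bar d_n(\sigma,\mu_z)$.

For $v\in\mathfrak g^+$, the $N$-invariance of $\mu_z$ and (2.2) give
$$\mathbb E\|e^v\sigma-\sigma\|=\sum_E\mu(e^vE\,\triangle\,E)\le2\sum_{i\ge1}\mu(\partial_{|A^{-i}v|}\mathcal P)=O(|v|).$$
Let $\sigma'$ be any of the random measures $\mathcal K^j\sigma$ or $\mathcal K^j\mu_z$, $j\ge0$. Using (2.3) when $j\geq 1$, we get
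$$\mathbb E\sigma'=\mu,\qquad\mathbb E\|e^v\sigma'-\sigma'\|=O(|v|/r)\quad(v\in\mathfrak g^+).$$

We compare $\mathcal K\sigma'$ with $T^{2\ell}\sigma'$. The factor $e^{r\xi^+}$ of the noise changes $T^{2\ell}\sigma'$ by $O(|A^{-2\ell}\xi^+|)=O(1/n)$ in expected total variation. The factor $e^{r\xi^0}e^{r\xi^-}$ moves each of the next $n$ iterates of a point by $O(rn^{d-1})=O(1/n)$. Each iterate has mean law $\mu$, so by (2.2) it changes atom with probability $O(1/n)$. Therefore
$$\mathbb E\,\bar d_n(\mathcal K\sigma',T^{2\ell}\sigma')=O(1/n).$$
Put $t=2\ell J$. Iterating and using (2.1), we obtain
$$\mathbb E\,\bar d_n(\mathcal K^J\sigma,T^t\sigma)+\mathbb E\,\bar d_n(\mathcal K^J\mu_z,T^t\mu_z)=O(t/n)=o(1).\tag{4.1}$$

Let $\omega(\theta)$ be the measure of the set of $x$ for which the connected set $xC_\theta$ meets the boundary of $\mathcal P$. Then $\omega(\theta)\to0$ as $\theta\to0$. Since $T(xC_\theta)=(Tx)C_\theta$,
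$$\mathbb E\,\bar d_n(\mathcal K^J\sigma,\mathcal C_\theta\mathcal K^J\sigma)\le\omega(\theta).\tag{4.2}$$
Finally, $\Pi\mathcal K^J\sigma=\mathcal K^J\mu_z$. Convexity, $\mathbb E\sigma=\mu$ and Proposition 4.2 give
$$\mathbb E\|\mathcal C_\theta\mathcal K^J\sigma-\mathcal K^J\mu_z\|=o(1).\tag{4.3}$$
By (2.1) and (4.1)–(4.3), $\mathbb E\,\bar d_n(\sigma,\mu_z)\le\omega(\theta)+o(1)$. Let $m\to\infty$, then $n\to\infty$, then $\theta\to0$. ∎

### 4.3. Proof of Proposition 4.2

Put $\sigma_j^y=\mathcal K^{j-1}(\kappa_r*\delta_y)$. As $T$ preserves $\mu$, it suffices to estimate $\int\|(\mathcal C_\theta-\Pi)\sigma_J^y\|\,d\mu(y)$. Fix a compact set $K$.

*Choice of a step.* Let $D$ denote relative entropy, and put $I_j(y)=D(\sigma_j^y\,\|\,\mu)\ge0$. For $y\in K$ the density of $\sigma_1^y$ is $O(r^{-d-1})$, so $I_1(y)=O(\log n)$. Since $T$ and $G$ preserve $\mu$,
$$I_j(y)-I_{j+1}(y)=\int D\big(wT^{2\ell}\sigma_j^y\,\big\|\,\sigma_{j+1}^y\big)\,d\kappa_r(w)\ \ge0.$$
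Hence there is $j<J$, independent of $y$, with $\int_K(I_j-I_{j+1})\,d\mu=O(J^{-1}\log n)$. For $y\in K$ outside a set of measure $o(1)$, this difference is at most $n^{-9/20}$. For such $y$, Pinsker's inequality provides $w\in\operatorname{supp}\kappa_r$ with
$$\|wT^{2\ell}\sigma_j^y-\sigma_{j+1}^y\|\le2n^{-9/40}.\tag{4.4}$$

*Flatness halfway through the step.* We claim that, for these $y$ and large $n$, the measure $\psi^y=T^\ell\sigma_j^y$ is $n$-flat. By (2.3) applied to $\sigma_j^y$,
$$\|e^v\psi^y-\psi^y\|=O(n^d|A^{-\ell}v|).$$
For $n$-moves in $\mathfrak g^+$ this decays faster than any power of $n$. For $v\in\mathfrak g^0$ with $|v|\le n^{-d-1}$ it is $O(\ell^d/n)$. For $v\in\mathfrak g^-$, apply $wT^\ell$, and use (4.4) together with (2.3) for $\sigma_{j+1}^y$:
$$\|e^v\psi^y-\psi^y\|\le4n^{-9/40}+O(n^d|A^\ell v|).$$
For $n$-moves this is less than $n^{-1/5}$, which proves the claim.

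*Conclusion.* The operator $\mathcal C_\theta-\Pi$ commutes with $T$ and with convolutions. Hence $\|(\mathcal C_\theta-\Pi)\sigma_J^y\|\le\|(\mathcal C_\theta-\Pi)\psi^y\|$. The measures $\mathcal C_\theta\psi^y$ and $\Pi\psi^y$ both average to $\mu$ over $y\in X$. Integrating Lemma 3.5, and using the trivial bound $2$ for the remaining $y$, we get
$$\limsup_{n\to\infty}\int\|(\mathcal C_\theta-\Pi)\sigma_J^y\|\,d\mu(y)\le6\mu(K^c).$$
Since $K$ is arbitrary, the proof is complete. ∎

## 5. Proof of Theorem 1.6

Proposition 3.3(4) used finite generation of the lattice. We now build an infinitely generated lattice which translates a torus fibre by torsion points of unbounded order. Points of high order will occur too rarely to compensate for a unipotent shear. The notation of this section is independent of Section 3.

### 5.1. Choice of parameters

Let $\Theta=SL_2(\mathbb Z)$, $G_2=SL_2(\mathbb R)\ltimes\mathbb R^2$, $Z=SL_2(\mathbb R)/\Theta$ and $Y=G_2/(\Theta\ltimes\mathbb Z^2)$. Let $m$ be the Haar probability measure on $Y$. A point of $Y$ is a lattice $z$ together with a point of the torus $\mathbb R^2/z$. In each such torus, let $F_j$ be the group of the $4^j$ points of order dividing $2^j$. The matrix $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ acts ergodically on $Y$. This follows from the Howe–Moore theorem, since $\Theta$ is ergodic on $\mathbb T^2$.

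Put $\epsilon_j=2^{-j}/20$ for $j\ge1$. We construct closed sets $E_j\subset Y$ with $m(E_j)\le4^{-j-1}\epsilon_{j+1}/2$. Let $E_0$ be the closed fibrewise $\epsilon_0$-neighbourhood of the zero section, with $\epsilon_0$ small. Given $E_{j-1}$, set
$$E_j=\big\{y:\ \#\{0\le s<\ell_j:u^sy\in E_{j-1}+F_j\}\ge\epsilon_j\ell_j\big\}.$$
This set is closed and $F_j$-invariant. Since $m(E_{j-1}+F_j)\le\epsilon_j/2$, the ergodic theorem gives the required bound when $\ell_j$ is large.

Next choose increasing integers $n_j\ge\ell_j/\epsilon_j$ such that the fibrewise $1/n_j$-neighbourhood of $E_j$ has measure at most $\epsilon_j$. Finally choose $0=t_0<t_1<\cdots$ with $4^{3-t_j}\le\epsilon_j/n_j$ for $j\ge1$.

### 5.2. The lattice

Let $B_0$ be trivial. For $t_{j-1}<t\le t_j$ let $B_t=F_j\times(\mathbb Z/2)^{2(t-j)}$, where $F_j\subset\mathbb T^2$. These groups form an increasing chain with successive indices $4$.

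Consider the ray of groups with vertex groups $\mathbb Z/5,B_1,B_2,\dots$ and edge groups $B_0,B_1,\dots$. Its fundamental group is $\Gamma_0=(\mathbb Z/5)*\bigcup_t B_t$. The Bass–Serre tree is $5$-regular, with a fundamental ray $v_0,v_1,\dots$. As $\sum4^{-t}<\infty$, the group $\Gamma_0$ is a lattice in $G_1$ [BL].

The group $\Theta$ acts on the factors $F_j$. Hence it acts on $\Gamma_0$, and on the tree, where it fixes the ray. Projection to these factors defines a $\Theta$-equivariant homomorphism $\phi:\Gamma_0\to\mathbb T^2$ with dense image. Put
$$\Gamma=\{(\gamma\theta,(\theta,v)):\gamma\in\Gamma_0,\ \theta\in\Theta,\ v+\mathbb Z^2=\phi(\gamma)\}\subset G_1\times G_2.$$
This is a discrete subgroup. The product of fundamental domains for $\Gamma_0$ in $G_1$ and for $\Theta\ltimes\mathbb Z^2$ in $G_2$ is a fundamental domain for $\Gamma$. So $\Gamma$ is a lattice, and the second coordinate defines a measure preserving map $y:X=G/\Gamma\to Y$.

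We choose the first domain so that each of its elements $b$ satisfies $b^{-1}v_0=v_t$ for some $t$, called the height. Height $t$ has probability at most $5\cdot4^{-t}$.

Let $a\in G_1$ translate by $2$ along an axis through $v_0$, and let $T$ be translation by $(a,u)$. Suppose that $x$ has height $t\le t_j-2$. To return $Tx$ to the fundamental domain, we first apply an element of $\Theta$. We then apply some $\gamma\in\Gamma_0$ whose inverse moves a vertex at distance $2$ from $v_t$ onto the ray. Such a $\gamma$ lies in $(\mathbb Z/5)*B_{t+2}$, so $\phi(\gamma)\in F_j$. Thus
$$\mu\{x:y(Tx)\notin uy(x)+F_j\}\le\epsilon_j/n_j.\tag{5.1}$$

### 5.3. The Pinsker factor is $Z$

Delete an edge of the axis of $a$. If $b$ fixes one of the two resulting half-trees pointwise, then $a^iba^{-i}\to e$ in one direction of time. Such elements generate the stabilizers of all edges of the axis. Hence they generate the stabilizers of its vertices, and so all of $G_1$.

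Take a finite partition into sets invariant under a compact open subgroup of $G_1$. The names of $x$ and $bx$ agree after a fixed time in that direction, so one of the two tail algebras is $b$-invariant. Both tails equal the Pinsker algebra of the factor generated by the partition. An increasing sequence of such partitions generates the $\sigma$-algebra. Therefore every set in the Pinsker algebra of $T$ is $G_1$-invariant.

The closure of the projection of $\Gamma$ to $G_2$ is $\Theta\ltimes\mathbb R^2$, so $G_1$-invariant sets come from $Z$. The map $u$ on $Z$ is ergodic and has zero entropy. Hence $Z$ is the Pinsker factor, and $T$ is ergodic.

### 5.4. There is no splitting

Suppose that $T$ is the product of a Bernoulli shift, of any entropy, and a zero entropy system. The latter must be $Z$. So we may write $x=(z,\omega)$, where $(\omega_t)$ is an i.i.d. sequence independent of $z$.

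Let $n=n_k$ with $k$ large. Cut a reduced fundamental parallelogram of each lattice $z$ into cells of diameter at most $n^{-2}$, and let $q(x)$ be the cell containing $y(x)$. The logarithm of the length of the shortest vector of $z$ is integrable, so $H(q\,|\,z)=O(\log n)$.

Marton's inequality [M] states that the $\bar d$-distance from a measure $\beta'$ to an $n$-fold product measure $\beta$ is at most $(D(\beta'\|\beta)/2n)^{1/2}$. Apply it conditionally on $(z,q)$. We obtain a pair $(x,x')$ over the same $z$, each with law $\mu$, such that:

- $x'$ is independent of $q(x)$ given $z$;
- the expected proportion of $t\in[0,n)$ with $\omega_t\ne\omega'_t$ is $o(1)$ as $k\to\infty$.

Put $w_t=y(T^tx)-y(T^tx')\in Y$ and $d_j=\frac1n\sum_{t=0}^{n-1}\mathbb P(w_t\in E_j)$. The map $y$ can be approximated in measure by functions of $z$ and finitely many $\omega_t$. Hence
$$d_0\to1\quad\text{as }k\to\infty.\tag{5.2}$$

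Now let $1\le j\le k$. By (5.1), with probability at least $1-2\epsilon_j$ we have $w_{t+s}\in u^sw_t+F_j$ for all $s<\ell_j$. On this event, if $w_t\notin E_j$, then $w_{t+s}\in E_{j-1}$ for fewer than $\epsilon_j\ell_j$ values of $s$. Averaging over $t$ gives
$$d_{j-1}\le d_j+3\epsilon_j+\ell_j/n\le d_j+4\epsilon_j.$$

Similarly, with probability at least $1-2\epsilon_k$ we have $w_t\in u^tw_0+F_k$ for all $t<n$. Let $\tilde w$ be the center of the cell $q(x)$ minus $y(x')$. By independence, $\tilde w$ has law $m$. Moreover, $u^tw_0$ is within $1/n$ of $u^t\tilde w$ for $t<n$. Since $E_k$ is $F_k$-invariant, the choice of $n_k$ gives $d_k\le3\epsilon_k$. Therefore
$$d_0\le3\epsilon_k+4\sum_{j\ge1}\epsilon_j<\tfrac12,$$
which contradicts (5.2). ∎

## 6. Appendix: Proof of Lemma 3.5

We return to the notation of Section 3 and begin with two approximation lemmas.

**Lemma 6.1.** *There is $b'$ such that, for $0<\epsilon<1/2$, every element of $R_1$ has the form $e^we^v\lambda$, with $w\in\mathfrak r_1$, $|w|\le\epsilon$, $v\in\bar{\mathfrak m}$, $|v|\le\epsilon^{-b'}$ and $\lambda\in\Lambda$.*

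*Proof.* We use only that $\bar{\mathfrak m}$ is an ideal of $\mathfrak r$ defined over a number field, and we induct on $\dim R$. If $\bar{\mathfrak m}\ne0$, it meets the center of $\mathfrak r$ in a nonzero subspace $W$ defined over a number field. Let $W'$ be the smallest rational subspace containing $W$. It is central, and $\exp W'$ modulo its intersection with $\Lambda$ is a torus $\mathbb T^k$.

No nonzero $m\in\mathbb Z^k$ vanishes on $W$. By Liouville's inequality, the restriction of $m$ to $W$ has norm at least a constant times $|m|^{-b_0}$, for some $b_0$. Let $\varphi\ge0$ be a standard bump function of integral one supported in a given $\epsilon$-ball of $\mathbb T^k$. Its average over a cube of side $t$ in $W$ is
$$1+O\Big(t^{-1}\sum_m|\hat\varphi(m)||m|^{b_0}\Big)=1+O(t^{-1}\epsilon^{-b_0-k}).$$
This is positive when $t$ is a large power of $1/\epsilon$. So the assertion holds for elements of $\exp W'$.

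Apply the induction hypothesis to $R/\exp W'$, and lift the two vectors with comparable norms. What remains is an element of $\exp W'$. Decompose it and absorb its factors, which are central. Increasing $b'$ takes care of the constants. ∎

The second lemma is the Solovay–Kitaev theorem, with control of initial subwords. Give $S$ a left-invariant Riemannian metric, and write $|s|=\operatorname{dist}(s,e)$.

**Lemma 6.2.** *Every dense subgroup of $S$ contains a finite symmetric set $F$ with the following property, for some $c>0$. For $0<\epsilon<1/2$, each $s$ with $|s|\le1$ is within $\epsilon$ of a word in $F$ of length $O(\log^c(1/\epsilon))$, all of whose initial subwords have norm at most $c$.*

*Proof.* We first approximate every $s$ with $|s|\le t\le 1$ to within $t/2$. Let $\lambda(t)$ bound the lengths of the words used, and let $D(t)$ bound the norms of their initial subwords. Fix a small $t_1$. For $t\ge t_1$, single letters from a fine finite net $F$ suffice.

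Let $t<t_1$. Choose a basis of $\mathfrak s$ consisting of brackets $[y_i,z_i]$. Write $\log s=\sum c_i[y_i,z_i]$, and put $a_i=\exp(c_it^{-1/2}y_i)$ and $b_i=\exp(t^{1/2}z_i)$. These elements have norm $O(\sqrt t)$. If $a_i',b_i'$ are within $\epsilon_0\sqrt t$ of $a_i,b_i$, the Campbell–Hausdorff formula gives
$$\operatorname{dist}\Big(s,\prod_i[a_i',b_i']\Big)=O(\epsilon_0t+t^{3/2}).$$
This is at most $t/2$ if the constants $\epsilon_0$ and $t_1$ are small. Such $a_i',b_i'$ are obtained by halving the error a bounded number of times, at scales comparable to $\sqrt t$. Thus
$$\lambda(t)\le c_1\sup\lambda(t'),\qquad D(t)\le c_1\sqrt t+\sup D(t'),$$
with suprema over $t^{2/3}\le t'\le t^{1/3}$.

The recursion reaches $[t_1,1]$ after $O(\log\log(1/t))$ steps, and the scales grow at least geometrically. So $\lambda(t)$ is at most polylogarithmic in $1/t$, and $D(t)$ is bounded. Now halve the error successively at the scales $1,1/2,1/4,\dots$ until it is below $\epsilon$. ∎

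*Proof of Lemma 3.5.* Put $\eta=n^{-1/5}$ and $b=(d+1)^2$. For an $n$-flat measure $\psi$, let $f$ be the density of $\kappa_{n^{-d-1}}*\psi$. Then $\|f\mu-\psi\|\le3\eta$. Hence
$$\|f\circ w-f\|_1\le7k\eta\quad\text{if $w$ is a product of $k$ $n$-moves.}\tag{6.1}$$
On compact sets the gradient of $f$ is $O(n^b)$. Lift $f$ to $\hat X$. For a compact set $Q\subset\hat X$ and $p\in P$, define
$$\rho(Q,p)=\sup_\psi\int_Q|f(xp)-f(x)|\,d\hat\mu(x).$$
This quantity depends on $n$, and implied constants below may depend on $Q$. It vanishes for $p\in\Gamma$, and
$$\rho(Q,pq)\le\rho(Q,p)+\rho(Qp,q),\qquad\rho(Q,p^{-1})=\rho(Qp^{-1},p),\tag{6.2}$$
$$\rho(Q,e^w)=O(n^b|w|)\quad(w\in\mathfrak p,\ |w|\le1).\tag{6.3}$$
So the elements $p$ with $\rho(Q,p)=O(\eta)$ for every $Q$ form a subgroup $\mathcal G\supset\Gamma$.

*Step 1: from left to right translations.* Let $N'$ be either $N$ or the simply connected group $M$ with Lie algebra $\mathfrak m$. Let $m$ be a right Haar measure on $N'$, and $B\subset N'$ a compact neighbourhood of $e$. Suppose that $p$ lies in a fixed compact set, and that for each $x\in Q$ the image of $xp$ in $X$ lies in $Bx$. Then
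$$m(B)\,|f(xp)-f(x)|\le\int_B|f(w\,xp)-f(xp)|\,dm(w)+\int_{B^2}|f(wx)-f(x)|\,dm(w).$$
Integrating over $Q$ gives
$$\rho(Q,p)=O\Big(\frac{m(B^2)}{m(B)}\sup_\psi\sup_{w\in B^2}\|f\circ w-f\|_1\Big).\tag{6.4}$$

For fixed $p\in\bar N$, the hypothesis holds with a fixed $B\subset N$, because $N$ is normal. The elements $e^v$ with $v\in\mathfrak g^\pm$ and $|v|\le1$ generate $N$. By Baire's theorem, products of boundedly many of them cover $B^2$. So (6.1) and (6.4) give $\bar N\subset\mathcal G$. In particular, $\mathcal G$ is dense in $P$.

*Step 2: the group $R_1$.* We claim that each $e^y\in M$ is a product of boundedly many elements $e^v$, $v\in\mathfrak g^\pm$, with $|v|$ polynomially bounded in $|y|$.

By Lemma 3.2, $\mathfrak m$ has a basis of vectors $y_i=\operatorname{Ad}(w_i)v_i$, with $w_i\in N$ and $v_i\in\mathfrak g^\pm$. The claim holds for $e^{ty_i}=w_ie^{tv_i}w_i^{-1}$. Each quotient of the lower central series of $\mathfrak m$ is spanned by iterated brackets of the $y_i$. Modulo the next term of the series, a multiple of such a bracket is realized by an iterated group commutator of $e^{ty_{i_1}},e^{y_{i_2}},\dots$. Removing these quotients one at a time proves the claim, with polynomial bounds supplied by the Campbell–Hausdorff formula.

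Let $B_t\subset M$ be the exponential of the set of vectors whose component in the $i$-th layer of this series has norm at most $t^i$ for each $i$. For $t\ge1$ we have $B_t^2\subset B_{O(t)}$, and hence $m(B_t^2)=O(m(B_t))$. If $t$ is a fixed power of $n$ and $n$ is large, each element of $B_t^2$ is a product of boundedly many $n$-moves.

Let $p$ range over a compact subset of $R_1$. Write $p=e^we^v\lambda$ by Lemma 6.1, with $\epsilon=n^{-b-1}$. The element $p'=e^v\lambda$ stays in a compact set. For $x$ in a compact set, the image of $xp'$ in $X$ is $e^{v'}x$, where $v'\in\mathfrak m$ and $|v'|$ is polynomial in $n$. Apply (6.4) to $p'$ with $B=B_t$, and (6.3) to $e^w$. This gives
$$\rho(Q,p)=O(\eta)\quad\text{uniformly on compact subsets of }R_1.\tag{6.5}$$

*Step 3: the group $S$.* The commutator subgroup of $\mathcal G$ lies in $SR_1$ by Proposition 3.3(3), and its closure contains $S$. Since $R_1\subset\mathcal G$, it follows that $\mathcal G\cap S$ is dense in $S$. Apply Lemma 6.2 to this subgroup with $\epsilon=n^{-b-1}$. The initial subwords stay in a fixed compact set, so (6.2) and (6.3) yield
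$$\sup_{s\in S,\ |s|\le1}\rho(Q,s)=O(\eta\log^cn)=o(1).\tag{6.6}$$

*Step 4: the group $C$, and conclusion.* Let $f'$ be the density of $\mathcal C_\theta(f\mu)$, and define $\rho'$ from $f'$ as $\rho$ was defined from $f$. Then $\rho'$ satisfies (6.2). Since $C$ is central, $\rho'(Q,p)\le\rho(QC_\theta,p)$. For $w\in\mathfrak c$ with $|w|\le1$, the sets $C_\theta$ and $e^wC_\theta$ differ by a set of volume $O(|w|)$. So $\rho'(Q,e^w)=O(|w|)$, uniformly in $n$.

Let $\Omega\subset P$ be compact and let $0<\epsilon<1$. Consider the products $spe^w$, where $s\in S$ and $p\in R_1$ lie in the unit balls, $w\in\mathfrak c$ and $|w|\le\epsilon$. By Proposition 3.3(4) they form a neighbourhood $O_\epsilon$ of $e$. Cover $\Omega$ by finitely many sets $q_iO_\epsilon$, with $q_i\in\mathcal G$ lying in a compact set independent of $\epsilon$. By (6.2), (6.5) and (6.6),
$$\sup_{p\in\Omega}\rho'(Q,p)\le o(1)+O(\epsilon).$$
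Hence this supremum tends to zero.

Choose $Q$ mapping onto $K$. There is a compact set $\Omega$ such that, for each $\hat x\in Q$, the image of $\hat x\Omega$ contains the part of $K$ in the fibre through $\hat x$. The fibre measure is the image of Haar measure on $P/\Gamma$. Therefore
$$\int_K\int_K|f'(x)-f'(x')|\,d\mu_{\pi x}(x')\,d\mu(x)=O\Big(\sup_{p\in\Omega}\rho'(Q,p)\Big)=o(1).$$
The same integral over all pairs bounds $\|\mathcal C_\theta(f\mu)-\Pi(f\mu)\|$. The pairs with $x\notin K$ contribute at most $\mathcal C_\theta(f\mu)(K^c)+\Pi(f\mu)(K^c)$. By symmetry, so do the pairs with $x'\notin K$. Replacing $f\mu$ by $\psi$ costs $O(\eta)$, and the lemma follows. ∎
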